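# Flat Connections at Infinity in Quantum Chern–Simons Theory: Counterexamples to the AJ and Gunningham–Safronov Conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that quantum $SL_2$ Chern–Simons theory has states that the classical AKSZ field theory does not account for. First we disprove the AJ conjecture. For the untwisted Whitehead double of any torus knot, the classical limit of every recursion of the coloured Jones function has an explicit factor that does not divide the $A$-polynomial. Then we prove a lower bound for the dimensions of skein modules of Dehn fillings of two-bridge knots, which counts flat connections at infinity. It disproves the conjecture of Gunningham and Safronov, with arbitrarily large error on hyperbolic manifolds. Finally, we exhibit closed 3-manifolds with equivalent $(-1)$-shifted symplectic stacks of local systems whose skein modules have different dimensions.

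# 1. Introduction

When a classical field theory is quantized, its states are expected to concentrate on solutions of the classical equations as Planck's constant tends to zero. For Chern–Simons theory with gauge group $SL_2(\mathbb C)$ both sides of this expectation are rigorously defined. It has been turned into two precise conjectures, one for knots and one for closed 3-manifolds. Our goal in this paper is to disprove both and to locate the extra states.

## 1.1. The Classical Story

Calaque, Haugseng and Scheimbauer [CHS], building on [AKSZ, PTVV], attach an oriented extended topological field theory to every shifted symplectic derived stack. For the target $BSL_2$ it sends a manifold $N$ to the derived stack $\mathrm{Loc}(N)$ of $SL_2$-local systems. Three of its features matter here:

- If $N$ is a closed oriented 3-manifold, then $\mathrm{Loc}(N)$ is $(-1)$-shifted symplectic. The form is natural for maps that preserve the fundamental class.
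- The exterior $E_K$ of a knot $K$ gives a Lagrangian morphism $\mathrm{Loc}(E_K)\to\mathrm{Loc}(T^2)$. The eigenvalues $(M,L)$ of the meridian and longitude sweep out a subset of $(\mathbb C^\times)^2$. Its one-dimensional part is the zero set of the *$A$-polynomial* $A_K(M,L)$ of [CCGLS], in which we include the factor $L-1$.
- Gluing manifolds corresponds to taking fibre products of stacks.

Quantization is not treated in [CHS]. One would like it to be a further functor, applied to these classical values.

## 1.2. Two Conjectures on Quantization

The quantum state of a knot exterior is the coloured Jones function $J_K\colon\mathbb Z\to\mathbb C[t^{\pm1}]$. It satisfies a linear recursion [GL]. We write the minimal one as $\alpha_K(t,M,L)J_K=0$, where $M$ multiplies by $t^{2n}$, $L$ shifts $n$, and the coefficients are coprime polynomials.

**The AJ conjecture** ([Ga]; see also [FGL, Gu, Lê]). *The polynomials $\alpha_K(1,M,L)$ and $A_K(M,L)$ agree up to a factor that depends only on $M$.*

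The quantum state space of a closed 3-manifold $N$ is its Kauffman bracket skein module $\mathrm{Sk}(N)$ over $\mathbb C(t)$, which is finite-dimensional [GJS]. On the classical side, the representation scheme of $\pi_1N$ carries a perverse sheaf of vanishing cycles. Its cohomology is the framed Floer homology $HP^*_\#(N)$ of [AM].

**The Gunningham–Safronov conjecture** ([GS]; see also [DKS1]). *For every closed connected oriented 3-manifold, $\dim\mathrm{Sk}(N)=\operatorname{rank}HP^0_\#(N)$.*

## 1.3. Overview of Results

Consider the irreducible polynomial
$$F(M,L)=L^2-(M^4-4M^2+1)L+M^4 .$$

**Theorem A** (see §2.5 and §2.6). *Let $K$ be an untwisted Whitehead double, with either clasp, of a non-trivial torus knot. For one choice of sign, $F(M,L^{\pm1})$ divides the classical limit of every recursion for $J_K$. For neither choice does it divide $A_K$. In particular, the AJ conjecture is false.*

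The extra factor is not a repeated factor, a function of $M$, or a power of $L-1$. It describes flat connections on the two pieces of the knot exterior that have the same traces along the separating torus but cannot be glued.

For closed manifolds our starting point is a positive result. Let $K$ be a two-bridge knot and $\gamma$ a slope. The *Culler–Shalen seminorm* $\|\gamma\|$ is the degree of the function $\operatorname{tr}\gamma$ on the curve of non-abelian characters.

**Theorem B** (see §3.3). *Let $\gamma=p\mu+r\lambda$ be any slope of a two-bridge knot $K$, and let $\epsilon\in\{0,1\}$ be the parity of $p$. Then the Dehn filling $K(\gamma)$ satisfies*
$$\dim\mathrm{Sk}(K(\gamma))\ \ge\ 1+\big\lfloor |p|/2\big\rfloor+\tfrac12\big(\|\gamma\|-\epsilon\|\mu\|\big).$$

The right-hand side counts solutions of the filling equation on the *completed* character curve. At a boundary slope some solutions may be ideal points, and we find them in §4.1 for double twist knots.

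**Theorem C** (see §4.2). *For all $m,k\ge1$ there is a filling $N_{m,k}$ of a double twist knot with*
$$\dim\mathrm{Sk}(N_{m,k})\ \ge\ \operatorname{rank}HP^0_\#(N_{m,k})+2k .$$
*It is hyperbolic if $m\ge2$. In particular, the Gunningham–Safronov conjecture is false.*

The smallest example is 4-surgery on the figure-eight knot, where the skein module has dimension at least $7$ and the Floer group has rank at most $5$. No other invariant of the classical phase space can replace $HP^0_\#$:

**Theorem D** (see §4.3). *For each $k\ge1$ there is a degree one map from $N_{1,k}$ to a spherical manifold $P_k$ that induces an equivalence $\mathrm{Loc}(P_k)\simeq\mathrm{Loc}(N_{1,k})$ of $(-1)$-shifted symplectic stacks, while*
$$\dim\mathrm{Sk}(P_k)\le 2k+3,\qquad \dim\mathrm{Sk}(N_{1,k})\ge4k+3 .$$

Thus the skein theory is not the composite of the AKSZ theory with any functor defined on Lagrangian correspondences.

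Our knots in Theorem A are satellites, so the AJ conjecture for hyperbolic knots is untouched. We also do not decide whether $A_K$ always divides $\alpha_K(1,M,L)$, or whether $\dim\mathrm{Sk}\ge\operatorname{rank}HP^0_\#$ always holds.

**Remark (Related works).** The AJ conjecture is known for many two-bridge and pretzel knots [Lê, LT] and for many cables of torus knots [RZ]. Comparing recursions for Habiro's cyclotomic coefficients with the $A$-polynomial is an idea of Garoufalidis and Sun [GaS]. Zheng [Zh] proved the volume conjecture for Whitehead doubles of certain torus knots. The volume that appears there is that of the Whitehead link, whose complete structure lies on the curve $F=0$.

Detcherry, Kalfagianni and Sikora [DKS1] computed skein modules under a tameness hypothesis. For the figure-eight knot they obtained equality in Theorem B at the slopes other than $0,\pm4$. The same expression occurs in the surgery formula of Boden and Curtis [BC]. Viewing skein modules of knots as equivariant modules over a quantum torus goes back to [FGL, BS], and the role of the sign representation is visible in [BS]. Flat connections at infinity have been proposed in a different setting, that of resurgence, in [GP].

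## 1.4. Notation

- We put $v=t^2$, $q=t^4$ and $\Bbbk=\mathbb C(t)$. The Kauffman variable is $A=-t$. A bar denotes specialization at $t=1$.
- We put $\{n\}=v^n-v^{-n}$ and $\{n\}!=\{n\}\cdots\{1\}$, with $1/\{n\}!=0$ for $n<0$.
- $J_K(n)$ uses the $n$-dimensional representation and the zero framing. It equals $\{n\}/\{1\}$ for the unknot, and $J_K(-n)=-J_K(n)$.
- $\mathcal A_0$ is the $\mathbb C[t^{\pm1}]$-algebra with basis $E_\alpha$, for $\alpha\in\mathbb Z\mu\oplus\mathbb Z\lambda$, and product $E_\alpha E_\beta=t^{\alpha\wedge\beta}E_{\alpha+\beta}$, where $\lambda\wedge\mu=1$.
- We write $M=E_\mu$ and $L=E_\lambda$, so that $LM=vML$. We put $\mathcal A=\mathcal A_0\otimes\Bbbk$, and $\sigma$ is the involution $E_\alpha\mapsto E_{-\alpha}$.
- A *recursion* for $J_K$ is an element $P\in\mathcal A_0$ with $(PJ_K)(n)=0$ for all large $n$. Its *classical limit* is $\bar P\in\mathbb C[M^{\pm1},L^{\pm1}]$.

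Background on skein modules and two-bridge knots is collected in Appendix A.

# 2. The Recursion of a Whitehead Double

In this chapter we prove Theorem A. After describing the idea in §2.1, we compute the cyclotomic coefficients of the double in §2.2. We place them in a difference module in §2.3 and show in §2.4 that one particular branch of this module cannot be removed. We return to the coloured Jones function in §2.5 and compute the classical side in §2.6.

Throughout, $C$ is the torus knot of type $(p_1,p_2)$, $p=p_1p_2\ge6$, and $K$ is an untwisted double of $C$. Theorem A is invariant under taking mirror images, so we may choose the handedness of $C$.

## 2.1. The Extra Factor: Idea

The exterior of $K$ is the union of $E_C$ and the exterior of the Whitehead link along a torus. Both pieces have representations that are parabolic on this torus, and on the Whitehead link these form the curve $F=0$. Their cusp shapes generically differ from that of $C$, so they do not glue.

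The quantum gluing is a sum over a colour. Its stationary points satisfy an equation $(\xi+2)T(\xi)=0$, where $\xi$ is the trace of the meridian of $C$. The factor $T$ describes honest representations, and $\xi=-2$ describes the mismatched ones.

The danger is that the branch $\xi=-2$ might split off and be invisible to $J_K$. It cannot, because its amplitude has a square root singularity, whereas a summand defined by rational functions would give an integer exponent. The proofs below do not rely on this description.

## 2.2. Cyclotomic Coefficients

Put $D_k(M)=\prod_{i=-k}^k(Mv^i-M^{-1}v^{-i})$. Habiro [Ha] proved that
$$\{1\}J_K(n)=\sum_{k\ge0}H_k\,D_k(v^n),\qquad H_k\in\mathbb Z[v^{\pm1}].$$
The sum is finite, since $D_k(v^n)=0$ for $k\ge|n|$.

**Notation 2.1.** For $j\in\mathbb Z$ and $k\ge0$ let
$$f(j)=J_C(2j+1),\qquad b_k(j)=\frac{(-1)^j}{\{k-j\}!\,\{k+j+1\}!},\qquad u_k=\sum_{j\in\mathbb Z}b_k(j)f(j).$$

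For the appropriate handedness of $C$, Morton's formula [Mo] reads
$$\{1\}f(j)=q^{pj(j+1)}\sum_{r=-j}^jq^{-pr^2}\big(vq^{(p_1-p_2)r}-v^{-1}q^{(p_1+p_2)r}\big)\qquad(j\ge0).$$
Together with $f(-1-j)=-f(j)$ it gives
$$q^{-pj}f(j)-q^{pj}f(j-1)=\vartheta(q^j)\qquad(j\in\mathbb Z),\tag{2.1}$$
where $\vartheta$ is a Laurent polynomial over $\Bbbk$ of degree $p_1+p_2<p$.

**Lemma 2.2.**

1. We have $H_k=\frac12\{1\}(\pm1)^kv^{\pm k(k+3)/2}\{k\}!\,u_k$, with the sign determined by the clasp.
2. The sequence $u_k$ is not eventually zero.

*Proof.* Let $V_n$ be the $n$-dimensional colour, and put
$$P_k=\prod_{i=0}^{k-1}(V_2-v^{2i+1}-v^{-2i-1}),\qquad S_k=\prod_{i=1}^k\big(V_2^2-(v^i+v^{-i})^2\big).$$
We use the following results of [Ha].

- $H_k=\{1\}J_K(P_k)/\{2k+1\}!$.
- The Hopf link pairing satisfies $\langle P_k,S_l\rangle=\delta_{kl}\{2k+1\}!/\{1\}$.
- The Borromean rings coloured by $P_i,P_j,P_k$ evaluate to $\delta_{ij}\delta_{jk}(-1)^k\{2k+1\}!\,(\{k\}!)^2/\{1\}$.
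- An unknot coloured by $\sum_k(\pm1)^kv^{\pm k(k+3)/2}P_k/\{k\}!$ acts as a full twist on an even bundle of strands passing through it.

The Whitehead link is obtained from the Borromean rings by one such twist. Pairing with the $P_l$ therefore shows that the Whitehead pattern coloured by $P_k$ equals $(\mp1)^kv^{\pm k(k+3)/2}\{k\}!\,S_k$ in the solid torus. By the $q$-binomial theorem,
$$S_k=(-1)^k\{2k+1\}!\sum_{j=0}^kb_k(j)V_{2j+1}.$$
Since $b_k(j)f(j)$ is invariant under $j\mapsto-1-j$, this proves (1).

The coefficient of $S_k$ in $V_{2j+1}$ is $\{1\}\langle P_k,V_{2j+1}\rangle/\{2k+1\}!$. For fixed $k$ this is a Laurent polynomial in $q^j$. If $u_k$ were eventually zero, $f(j)$ would thus be a non-zero Laurent polynomial in $q^j$. Its degree would be non-negative, because $f(-1-j)=-f(j)$. The left side of (2.1) would then have degree at least $p$, which is impossible. ∎

## 2.3. A Difference Module

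We introduce variables $Y$ and $X$, standing for $v^{2k+1}$ and $v^{2j+1}$, and put $\xi=X+X^{-1}$. We use three rings of coefficients:
$$\mathbb F=\Bbbk(Y),\qquad \mathcal O=\Bbbk\big[Y^{\pm1},(Y\pm v^i)^{-1}:i\in\mathbb Z\big],\qquad\mathcal V=\mathbb C[t,Y]_{(t-1)} .$$
The ring $\mathcal O$ is a principal ideal domain, and $\mathcal V$ is a discrete valuation ring with residue field $\mathbb C(Y)$.

**Construction 2.3.** For $\eta(Z)=Z^a+Z^{-a}$ with $a\in\{\frac12,\frac32,\dots\}$, put
$$R_\eta=(YX^{1/2}-X^{-1/2})(X/v)^{-p}\,\eta(X/v)+(YX^{-1/2}-X^{1/2})(vX)^p\,\eta(vX),$$
and extend linearly in $\eta$. The substitution $X\mapsto X^{-1}$ exchanges the two summands, so $R_\eta$ is a polynomial in $\xi$.

For each of our three rings $\mathcal R$, let $\mathcal W(\mathcal R)$ be the quotient of $\mathcal R[\xi]$ by the $\mathcal R$-span of the $R_\eta$. Define
$$(\Phi g)(Y,\xi)=(Y+Y^{-1}-\xi)\,g(Y/q,\xi).$$

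**Lemma 2.4.**

1. $\mathcal W(\mathcal R)$ is free with basis $1,\xi,\dots,\xi^p$.
2. $\Phi$ descends to $\mathcal W(\mathcal R)$, and it is bijective on $\mathcal W(\mathcal O)$.
3. The reduction $\overline{\mathcal W}=\mathcal W(\mathcal V)/(t-1)$ is $\mathbb C(Y)[\xi]/\big((\xi+2)T\big)$, where $T$ is irreducible and $T(-2)\ne0$. On it, $\Phi$ is multiplication by $Y+Y^{-1}-\xi$.

*Proof.* For $\eta=Z^a+Z^{-a}$ the polynomial $R_\eta$ has degree $p+a+\frac12$ and leading coefficient $-v^{p+a}$. This gives (1).

From the factorization
$$Y+Y^{-1}-\xi=Y^{-1}(YX^{1/2}-X^{-1/2})(YX^{-1/2}-X^{1/2})$$
we get $\Phi R_\eta=v^{-1}R_{\eta'}$, where $\eta'=(Y/v+v/Y-Z-Z^{-1})\eta$. So $\Phi$ descends.

The cokernel of $\Phi$ on $\mathcal W(\mathcal O)$ is the quotient of $\mathcal O$ by the values of the $R_\eta$ at $X=Y$. For $a=\frac12$ this value is a monomial times $(Y^2-1)(Y+v)$, which is a unit. Hence $\Phi$ is surjective, and so it is bijective.

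At $t=1$ the $R_\eta$ span the ideal generated by $(\xi+2)T$, where
$$T=YG_{p-1}-G_p,\qquad G_i=\frac{X^{i+1/2}+X^{-i-1/2}}{X^{1/2}+X^{-1/2}} .$$
The polynomials $G_{p-1}(\xi)$ and $G_p(\xi)$ are coprime and $T$ is linear in $Y$, so $T$ is irreducible. Finally, $T(-2)=\pm\big((2p-1)Y+2p+1\big)$. ∎

Sequences in $\Bbbk$, taken up to finitely many terms, form an $\mathbb F$-vector space on which $Y$ acts by $v^{2k+1}$. For $g\in\mathbb F[\xi]$ put
$$u_k(g)=\sum_jb_k(j)f(j)\,g\big|_{Y=v^{2k+1},\,X=v^{2j+1}} .$$

**Lemma 2.5.** This defines an $\mathbb F$-linear map on $\mathcal W(\mathbb F)$ with $u_k(1)=u_k$ and $u_k(\Phi g)=u_{k-1}(g)$.

*Proof.* The second identity follows from $b_{k-1}(j)=b_k(j)\{k-j\}\{k+j+1\}$ and $\{k-j\}\{k+j+1\}=Y+Y^{-1}-\xi$.

It remains to show that $u_k(R_\eta)=0$ for large $k$. Up to a factor independent of $j$, the value of $R_\eta$ is
$$\{k+j+1\}q^{-pj}\eta(q^j)+\{k-j\}q^{p(j+1)}\eta(q^{j+1}).$$
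Put $\delta_k(j)=(-1)^j/(\{k-j\}!\{k+j\}!)$. Then
$$\{k+j+1\}b_k(j)=\delta_k(j)=-\{k-j+1\}b_k(j-1).$$
Shifting $j$ in the second summand and applying (2.1), we see that $u_k(R_\eta)$ is a multiple of $\sum_j\delta_k(j)\,\eta(q^j)\vartheta(q^j)$.

Here $\eta(q^j)\vartheta(q^j)$ is a fixed linear combination of the sequences $v^{cj}$ with $c$ odd. By the $q$-binomial theorem, $\sum_j\delta_k(j)y^{k+j}$ is a multiple of $\prod_{i=1}^{2k}(1-v^{2i-2k-1}y)$. This vanishes at $y=v^c$ when $c$ is odd and $|c|<2k$. ∎

## 2.4. The Residue Obstruction

We now compute the branch $\xi=-2$ to first order. Write $v=e^\varepsilon$, so that $\mathcal V/(t-1)^2=\mathbb C(Y)[\varepsilon]/(\varepsilon^2)$. Put
$$s_0=\frac{(Y+1)^2}{Y},\qquad B_0=Y+1,\qquad B_1=\frac{Y-1}2-p(Y+1).$$

**Lemma 2.6.** There is a $\mathcal V$-linear map $\psi\colon\mathcal W(\mathcal V)\to\mathcal V/(t-1)^2$ that reduces to evaluation at $\xi=-2$ and satisfies
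$$\psi(\Phi g)(Y)=\big(s_0+\varepsilon B_0/B_1\big)\,\psi(g)(Y/q).$$

*Proof.* Substitute $X=-e^x$, expand $g=g_0+g_2x^2+O(x^4)$, and set
$$\psi(g)=g_0+\varepsilon\,(B_0/B_1)\,g_2 .$$
Under this substitution $R_\eta$ becomes a constant multiple of
$$B(x)h(x-\varepsilon)-B(-x)h(x+\varepsilon).$$
Here $h(x)=e^{ax}-e^{-ax}$ is odd, and $B(x)=(Ye^{x/2}+e^{-x/2})e^{-px}=B_0+B_1x+O(x^2)$.

Modulo $\varepsilon^2$, $\varepsilon x^2$ and $x^4$, this expression equals $2h'(0)(B_1x^2-\varepsilon B_0)$. Hence $\psi(R_\eta)=0$. The formula for $\psi\circ\Phi$ follows from $Y+Y^{-1}-\xi=s_0+x^2+O(x^4)$. ∎

**Proposition 2.7.** Let $d_i\in\mathcal V$, almost all zero, and suppose that $\sum_id_i(v^{2k+1})\,u_{k-i}=0$ for all large $k$. Then $\sum_i\bar d_i\,s_0^i=0$ in $\mathbb C(Y)$.

*Proof.* After shifting $k$ we may assume that $d_i=0$ for $i<0$. Suppose the conclusion fails.

Let $\mathcal N\subset\mathcal W(\mathbb F)$ be the kernel of the map of Lemma 2.5. It is stable under $\Phi$, and it is a proper subspace by Lemma 2.2(2). The image $\overline{\mathcal N}$ of $\mathcal N\cap\mathcal W(\mathcal V)$ in $\overline{\mathcal W}$ has the same dimension as $\mathcal N$.

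By Lemma 2.4(3), $\overline{\mathcal N}$ is a proper ideal in the product of two fields
$$\overline{\mathcal W}=\mathbb C(Y)\times\mathbb C(Y)[\xi]/(T).$$
It contains the reduction of $\sum_id_i\Phi^i(1)$, which is non-zero at $\xi=-2$ by assumption. So $\overline{\mathcal N}$ is the first factor, and $\mathcal N$ is a line.

Let $g$ generate the $\mathcal O$-module $\mathcal N\cap\mathcal W(\mathcal O)$. By Lemma 2.4(2) we have $\Phi g=rg$ with $r\in\mathcal O^\times$. Thus
$$r=c(t)\,Y^e\prod(Y\pm v^i)^{e_{\pm,i}}.\tag{2.2}$$
Multiply $g$ by a power of $t-1$ so that it lies in $\mathcal W(\mathcal V)$ and has non-zero reduction. Then $r\in\mathcal V$, and $\psi(g)=f_0+\varepsilon f_1$ with $0\ne f_0\in\mathbb C(Y)$. Lemma 2.6 gives
$$r\equiv s_0\Big(1+\varepsilon Y\Big(\frac1{(Y+1)B_1}-2\frac{f_0'}{f_0}\Big)\Big)\pmod{\varepsilon^2}.$$

The function $B_1$ vanishes at $Y_0=-\frac{2p+1}{2p-1}$, which is not $0$ or $\pm1$. Since $Y_0+1=2/(1-2p)$ and $B_1'=(1-2p)/2$, the residue of $1/((Y+1)B_1)$ at $Y_0$ is $1$. The inner bracket therefore has residue $1-2\operatorname{ord}_{Y_0}f_0$, which is odd and hence non-zero.

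So the coefficient of $\varepsilon$ in $r$ has a pole at $Y_0$. By (2.2) it can have poles only at $0$, $\pm1$ and $\infty$. This is a contradiction. ∎

## 2.5. From Cyclotomic Coefficients to Colours

Let $\Gamma$ be the group of order four generated by $\sigma$ and the automorphism $(M,L)\mapsto(-M,L)$ of $\mathcal A_0$.

**Lemma 2.8.** For every recursion $P$ of $J_K$ there is a $\Gamma$-invariant $Q\in\mathcal A_0$ that annihilates $J_K$ on all of $\mathbb Z$ and satisfies $\bar Q=4\prod_{\gamma\in\Gamma}\gamma(\bar P)$.

*Proof.* Complete $\mathbb C[t^{\pm1},M^{\pm1}]$ at the ideal $(t-\sqrt{-1},\,M^2-1)$. The result is a product of two power series rings in two variables, centred at $M=1$ and $M=-1$. The algebra $\mathcal A_0$ acts on it, with $L$ substituting $vM$ for $M$. Each factor of $D_k$ lies in the ideal, so $\hat J=\sum_kH_kD_k$ converges.

The element $P\hat J$ vanishes on the curves $M=v^n$ for all large $n$. Infinitely many of these curves pass through each centre, so $P\hat J=0$.

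Since $\hat J$ changes sign under $M\mapsto M^{-1}$ and under $M\mapsto-M$, its annihilator is stable under $\Gamma$. We take for $Q$ the sum of the $\Gamma$-translates of the product of the four elements $\gamma(P)$. ∎

**Proposition 2.9.** The classical limit of every recursion of $J_K$ is divisible by $F(M,L^{\pm1})$, with the sign of Lemma 2.2.

*Proof.* The discriminant of $F$ in $L$ is $(M^2-1)^2(M^4-6M^2+1)$, so $F$ is irreducible. Its zero set is $\Gamma$-stable. It therefore suffices to treat an operator $Q$ as in Lemma 2.8.

Put $x=M^2+M^{-2}$, and suppose that $Q$ involves only powers $L^e$ with $|e|\le d$. For $k\ge d$, the quotient $D_k(v^eM)/D_{k-d}(M)$ is a Laurent polynomial in $t$, $M^2$ and $Y=v^{2k+1}$ that does not otherwise depend on $k$. At $t=1$ it equals
$$(x-Y-Y^{-1})^d\,L(Y,M)^e,\qquad\text{where}\quad L(Y,M)=\frac{M^2Y-1}{M^2-Y}.$$
As $Q$ is $\Gamma$-invariant, $QD_k/D_{k-d}$ is a polynomial in $x$.

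We have $xD_l=D_{l+1}+(q^{l+1}+q^{-l-1})D_l$. Hence
$$QD_k=\sum_ic_i(t,v^{2k+1})\,D_{k+i}\qquad(k\ge d)$$
for finitely many Laurent polynomials $c_i(t,Y)$, and these satisfy
$$\sum_i\bar c_i(Y)\,(x-Y-Y^{-1})^i=\bar Q\big(M,L(Y,M)\big).\tag{2.3}$$
For $k<d$, the element $QD_k$ is some finite combination of the $D_l$.

The matrix $(D_l(v^n))_{l\ge0,\,n\ge1}$ is triangular with non-zero diagonal. So $QJ_K=0$ implies
$$\sum_ic_i(t,v^{2l-2i+1})\,H_{l-i}=0\qquad\text{for all large }l .$$
By Lemma 2.2, $H_k/u_k$ is a product whose ratio of consecutive terms is $Y^{\pm1}-v^{\pm1}$, a unit of $\mathcal V$. Proposition 2.7 thus shows that (2.3) vanishes when
$$x-Y-Y^{-1}=\frac{s_0}{Y^{\pm1}-1}.$$

For the upper sign this equation is $Y^2-xY+x+3=0$. Inverting $L=L(Y,M)$ gives $Y=(LM^2+1)/(M^2+L)$, and then
$$(M^2+L)^2\,(Y^2-xY+x+3)=M^{-2}(M^2+1)^2\,F(M,L).$$
So $\bar Q$ vanishes on the curve $F=0$. For the lower sign we replace $Y$ by $Y^{-1}$, which replaces $L$ by $L^{-1}$. ∎

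## 2.6. The $A$-Polynomial

**Proposition 2.10.** Neither $F(M,L)$ nor $F(M,L^{-1})$ divides $A_K$.

*Proof.* Let $E_W\subset E_K$ be the exterior of the pattern, and let $\mu_C,\lambda_C$ be the meridian and longitude of $C$. Let $\rho\colon\pi_1E_K\to SL_2(\mathbb C)$ be a representation.

Suppose first that $\rho$ is abelian on $\pi_1E_C$. Then $\rho(\lambda_C)=1$, so the restriction of $\rho$ to $E_W$ factors through the group of the unknot. Hence $L=1$.

Otherwise the central element $\mu_C^{\pm p}\lambda_C$ of $\pi_1E_C$ is sent to $\pm1$. The group $H_1(E_W)$ is freely generated by $\lambda_C$ and the meridian of $K$, while $\mu_C$ and the longitude of $K$ are null-homologous in $E_W$. Twisting $\rho|_{E_W}$ by a sign character, we can therefore arrange that $\mu_C^{\pm p}\lambda_C\mapsto1$ without changing $(M,L)$. The resulting representation factors through the group of the twist knot with $p$ full twists.

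So every irreducible factor of $A_K$ is $L-1$ or a factor of the non-abelian $A$-polynomial of this twist knot. By [HS], the latter is irreducible over $\mathbb Z$ and has $L$-degree at least $2p-1\ge11$. It therefore has no common factor with an integer polynomial of $L$-degree $2$. ∎

Propositions 2.9 and 2.10 prove Theorem A.

# 3. Skein Modules of Dehn Fillings

Our goal in this chapter is to prove Theorem B. In §3.1 we identify the skein module of a filling with an eigenspace in a fibre of a module over $\mathcal A$. We bound its dimension by an equivariant index in §3.2, and we compute the index in §3.3.

Throughout, $K$ is a two-bridge knot and $\mathcal S$ is the skein module of $E_K$ over $\Bbbk$. It is a module over $\mathcal A^\sigma$ (§A.1), free of some finite rank $d$ over $\Bbbk[M+M^{-1}]$ (§A.3).

## 3.1. Fillings as Fibres

The idempotent $(1+\sigma)/2$ generates the unit ideal of $\mathcal A\rtimes\sigma$. Indeed, in the quotient by this ideal we have $E_\alpha=E_{-\alpha}$ and hence $E_{2\alpha}=1$ for all $\alpha$, which is incompatible with the commutation relations. So taking $\sigma$-invariants is an equivalence from $\sigma$-equivariant $\mathcal A$-modules to $\mathcal A^\sigma$-modules. We put
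$$V=\mathcal A\otimes_{\mathcal A^\sigma}\mathcal S,\qquad\text{so that}\quad V^\sigma=\mathcal S .$$

**Proposition 3.1.** For every slope $\gamma$, the space $\mathrm{Sk}(K(\gamma))$ is the $(-1)$-eigenspace of $\sigma$ on $V/(E_\gamma-1)V$. If $\delta\wedge\gamma=1$, the class of $n\in\mathcal S$ corresponds to a fixed non-zero multiple of $(E_\delta-E_{-\delta})n$.

*Proof.* Let $U$ be the equivariant right module corresponding to the filling solid torus. On $U^\sigma$, the element $E_\gamma+E_{-\gamma}$ is diagonalizable with simple eigenvalues $v^j+v^{-j}$, $j\ge1$ (§A.1).

Hence $E_\gamma$ acts locally finitely on $U$, with eigenvalues in $v^{\mathbb Z}$. Its generalized eigenspace for $v$ is a line, and $E_\delta$ permutes the generalized eigenspaces transitively. So $U\cong\mathcal A/(E_\gamma-1)\mathcal A$. The generator is $\sigma$-odd, since $2$ is not an eigenvalue on $U^\sigma$. The empty skein has $j=1$, so it is a multiple of the class of $E_\delta-E_{-\delta}$.

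By Lemma A.1 and the equivalence above,
$$\mathrm{Sk}(K(\gamma))=U^\sigma\otimes_{\mathcal A^\sigma}\mathcal S=(U\otimes_{\mathcal A}V)^\sigma.\qquad∎$$

**Lemma 3.2.** $V$ is free of rank $d$ over $\Bbbk[M^{\pm1}]$. The operator $E_\gamma-1$ has finite-dimensional kernel and cokernel on $V$, and
$$\dim\operatorname{coker}-\dim\ker=\mathrm{rk}_\gamma V:=\dim_{\Bbbk(E_\gamma)}\Bbbk(E_\gamma)\otimes_{\Bbbk[E_\gamma^{\pm1}]}V .$$

*Proof.* Let $n_1,\dots,n_d$ be a basis of $\mathcal S$. Then the $n_i$ and $Ln_i$ generate $V$ over $\Bbbk[M^{\pm1}]$. The torsion submodule is finite-dimensional, and $L$ rescales the eigenvalues of $M$ on it by $v^{\pm1}$, so it is zero. The rank is $d$ by Galois descent from $\Bbbk(M)$ to $\Bbbk(M+M^{-1})$.

Since $V$ has finite rank, each $n_i$ is annihilated by a non-zero element $\sum_{l=0}^ra_l(E_\gamma)E_\delta^l$ with $a_0a_r\ne0$. Multiply this relation by $E_\delta^j$. For large $|j|$ its extreme coefficients $a_0(v^jE_\gamma)$ and $a_r(v^jE_\gamma)$ do not vanish at $E_\gamma=1$.

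So finitely many of the $E_\delta^jn_i$ generate the localization of $V$ at the prime $(E_\gamma-1)$. The claim now follows from the structure of finitely generated modules over a discrete valuation ring. ∎

## 3.2. An Equivariant Index

Fix a basis of $V$ over $\Bbbk[M^{\pm1}]$. Call a subspace *positive* if it is commensurable with the $\Bbbk[M]$-span of this basis, and *negative* if it is commensurable with the $\Bbbk[M^{-1}]$-span. These notions do not depend on the basis. The $E_\alpha$ preserve them and $\sigma$ exchanges them.

**Definition 3.3.** Let $s$ be one of the involutions $\pm\sigma E_\alpha$. Choose a positive subspace $U$ with $U\cap sU=0$, and let $\tau(s)$ be the trace of $s$ on the finite-dimensional space $V/(U\oplus sU)$.

Shrinking $U$ adds a piece on which $s$ exchanges two summands, so $\tau(s)$ does not depend on $U$. We have $\tau(-s)=-\tau(s)$. Moreover, $\tau$ is invariant under conjugation by any automorphism that preserves positive subspaces.

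**Lemma 3.4.** Suppose $D\in\mathcal A$ has finite-dimensional kernel and cokernel on $V$, and $sD=Ds'$ for two such involutions. Then
$$\operatorname{tr}(s\mid\operatorname{coker}D)-\operatorname{tr}(s'\mid\ker D)=\tau(s)-\tau(s').$$

*Proof.* Choose a positive $U$ so small that the sum $U\oplus s'U$ is direct and meets $\ker D$ trivially. Then $DU\oplus sDU$ has finite codimension in $V$. Its first summand lies in a positive subspace and its second in a negative one, so $DU$ is positive. Now take traces in the exact sequence
$$0\to\ker D\to V/(U\oplus s'U)\to V/(DU\oplus sDU)\to\operatorname{coker}D\to0.\qquad∎$$

We apply this with $D=E_\gamma-1$, $s=\sigma$ and $s'=-\sigma E_\gamma$. Discarding the $(-1)$-eigenspace of the kernel, we obtain from Proposition 3.1 and Lemma 3.2:

**Corollary 3.5.** $\dim\mathrm{Sk}(K(\gamma))\ge\frac12\big(\mathrm{rk}_\gamma V-\tau(\sigma)-\tau(\sigma E_\gamma)\big)$.

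Since $E_{-\delta}(\sigma E_\alpha)E_\delta=\sigma E_{\alpha+2\delta}$, the number $\tau(\sigma E_\gamma)$ depends only on $\gamma$ modulo $2$. This lets us transfer information from the trivial filling to all other slopes.

**Lemma 3.6.** Let $\gamma=p\mu+r\lambda$ be a slope. Then $\tau(\sigma E_\gamma)=0$ if $p$ is odd, and $\tau(\sigma E_\gamma)=\tau(\sigma L)$ if $p$ is even. Moreover,
$$\tau(\sigma)=\operatorname{tr}\big(\sigma\mid V/(M-1)V\big)=d-2,\qquad\tau(\sigma L)=\operatorname{tr}\big(\sigma L\mid V/(M-t)V\big).$$

*Proof.* The grading of $\mathcal S$ by $H_1(E_K;\mathbb Z/2)$ gives an involution of $V$. It commutes with $\sigma$ and $L$ and anticommutes with $M$. For odd $p$ it conjugates $\sigma E_\gamma$ to its negative. For even $p$ we have $\gamma\equiv\lambda$ modulo $2$. This proves the first assertion.

Apply Lemma 3.4 with $s'=-s$, once to $(s,D)=(\sigma,\,M-M^{-1})$ and once to $(\sigma L,\,M/t-t/M)$. In each case the cokernel is a sum of two fibres, which the grading involution exchanges. This expresses $\tau(\sigma)$ and $\tau(\sigma L)$ as the stated traces.

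Finally, the $(-1)$-eigenspace of $\sigma$ on $V/(M-1)V$ is $\mathrm{Sk}(S^3)=\Bbbk$. ∎

## 3.3. Computing the Index

To compute $\tau(\sigma L)$ we specialize to $t=1$. Let $R=\mathbb C[t]_{(t-1)}$, and let $\mathcal S_R\subset\mathcal S$ be the skein module over $R$. It is free over $R[M+M^{-1}]$, and we choose $n_1,\dots,n_d$ to be a basis.

**Construction 3.7.** The $R[M^{\pm1}]$-module generated by the $n_i$ and $Ln_i$ is stable under $\mathcal A_0$ and $\sigma$. Let $\Lambda\subset V$ be its reflexive hull. It has the same stability properties, and it is projective because $R[M^{\pm1}]$ is regular of dimension two. Put $V_0=\Lambda/(t-1,M-1)\Lambda$.

**Lemma 3.8.** The characteristic polynomial of $L$ on $V_0$ is $(L-1)(L+1)^{d-1}$.

*Proof.* We can compute the characteristic polynomial on the free $\mathbb C[M^{\pm1}]$-module $\Lambda/(t-1)\Lambda$, and hence on its generic fibre. We have
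$$2L=(L+L^{-1})+(M-M^{-1})^{-1}\cdot(M-M^{-1})(L-L^{-1}),$$
and both $L+L^{-1}$ and $(M-M^{-1})(L-L^{-1})$ lie in $\mathcal A_0^\sigma$.

So the generic fibre is $\mathbb C(M)\otimes_{\mathbb C[M+M^{-1}]}\mathcal S_R/(t-1)$. By §A.3 this equals $\mathbb C(M)\times\mathbb C(M)[y]/(\varphi)$, and $L$ acts on it as the eigenvalue of the longitude. This eigenvalue is $1$ on the first factor. On the second it is an element of $\mathbb C[M^{\pm1},y]/(\varphi)$ that equals $-1$ at $M=1$, by (A.1). ∎

Write $V_0=V_0'\oplus V_0''$ for the generalized eigenspaces of $1$ and $-1$. Both are $\sigma$-stable, and $V_0'$ is a line.

**Lemma 3.9.** The involution $\sigma$ acts on $V_0'$ by $-1$.

*Proof.* Let $\langle n\rangle$ denote the Kauffman bracket in $S^3$. Proposition 3.1 for the meridian gives an $R$-linear map $\chi\colon\Lambda/(M-1)\Lambda\to R$ with
$$\chi\sigma=-\chi,\qquad\chi\big((L-L^{-1})n\big)=c\,\langle n\rangle\quad(n\in\mathcal S_R),$$
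for some $c\ne0$. Put $m_b=(L-L^{-1})(L+L^{-1}+2)^b\,\emptyset$. At $t=1$ the bracket is evaluation at the trivial character, so $\chi(m_b)/c$ specializes to $4^b$. Hence the $(t-1)$-adic valuation of $\chi(m_b)$ does not depend on $b$. Let $a$ be larger than this valuation.

The finite-dimensional space $\Lambda/(t-1,M-1)^a\Lambda$ is the sum $T'\oplus T''$ of the generalized eigenspaces of $L$ for $1$ and $-1$. Both summands are stable under $t$, $M$ and $\sigma$. The quotient $T'/(M-1)T'$ is free of rank one over $R/(t-1)^a$, so $\sigma$ acts on it by the same sign as on $V_0'$.

If this sign were $+1$, then $\chi$ modulo $(t-1)^a$ would vanish on $T'$. But $m_b$ has no component in $T''$ for large $b$. This contradicts the choice of $a$. ∎

*Proof of Theorem B.* The trace of an involution of a free $R$-module equals the trace of its reduction. By Lemma 3.6, $\tau(\sigma)$ and $\tau(\sigma L)$ are therefore the traces of $\sigma$ and $\sigma L$ on $V_0$.

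On $V_0''$ we have $L=-u$, where $u$ is unipotent and $\sigma u\sigma=u^{-1}$. So $\sigma L=-u^{-1/2}\sigma u^{1/2}$ is conjugate to $-\sigma$ there. With Lemma 3.9 this gives $\tau(\sigma)+\tau(\sigma L)=-2$. Since $\|\mu\|=d-1$, we conclude that
$$\tau(\sigma)+\tau(\sigma E_\gamma)=\begin{cases}-2,&p\text{ even},\\ \|\mu\|-1,&p\text{ odd}.\end{cases}$$

By Corollary 3.5 it remains to show that $\mathrm{rk}_\gamma V\ge|p|+\|\gamma\|$. Put $x_\gamma=E_\gamma+E_{-\gamma}$. Its specialization $\operatorname{tr}\gamma$ has degree $|p|$ on the line of abelian characters and degree $\|\gamma\|$ on the non-abelian curve. So $\mathcal S_R/(t-1)$ contains $|p|+\|\gamma\|$ elements that are linearly independent over $\mathbb C[x_\gamma]$.

Lift them to $\mathcal S_R$. As $\mathcal S_R$ is torsion-free over $R$, a relation between the lifts over $\Bbbk[x_\gamma]$ could be rescaled to have non-zero reduction. So the lifts are independent over $\Bbbk[x_\gamma]$. Since they are $\sigma$-invariant, they are also independent over $\Bbbk[E_\gamma^{\pm1}]$. ∎

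# 4. Comparison with the Classical Phase Space

In this chapter we apply Theorem B at a boundary slope. We find solutions of the filling equation at infinity in §4.1. We compare with Floer homology in §4.2 and with the full derived stack in §4.3.

## 4.1. Solutions at Infinity

For $m,k\ge1$, let $K_{m,k}$ be the alternating double twist knot with $2m$ and $2k$ crossings in its two twist regions. In the notation of §A.3 its group is given by [HS]
$$W=w^{-k},\qquad w=(ba^{-1})^m(b^{-1}a)^m .$$
We put $\gamma=4m\mu-\lambda$ and $N_{m,k}=K_{m,k}(\gamma)$.

**Notation 4.1.** Let $U_j$ be the Chebyshev polynomials, with $U_{-1}=0$, $U_0=1$ and $U_{j+1}(y)=yU_j(y)-U_{j-1}(y)$. Put
$$s=U_{m-1}(y),\quad\alpha=U_{m-1}(y)-U_{m-2}(y),\quad\beta=U_m(y)-U_{m-1}(y),\quad\nu=y-M^2-M^{-2}.$$

Then $\beta-\alpha=(y-2)s$ and $\alpha\beta-(y-2)s^2=1$. By the Cayley–Hamilton theorem,
$$(ba^{-1})^m=\begin{pmatrix}\alpha&-Ms\\(2-y)M^{-1}s&\beta\end{pmatrix},\qquad(b^{-1}a)^m=\begin{pmatrix}\alpha&M^{-1}s\\(y-2)Ms&\beta\end{pmatrix}.$$
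Multiplying out gives
$$z:=\operatorname{tr}w=2+(y-2)s^2\nu,\qquad\varphi=U_k(z)-(1-s\alpha\nu)\,U_{k-1}(z).\tag{4.1}$$
By (A.1), the eigenvalue of $\gamma$ on the curve $\varphi=0$ is
$$E=M^{4m}\,\frac{\alpha M^2-\beta}{\beta M^2-\alpha}.\tag{4.2}$$
Every component of this curve has a point with $M=1$, and there $E=-1$. So the algebra $\mathcal B=\mathbb C[M^{\pm1},y]/(\varphi,E-1)$ is finite-dimensional, and $M\mapsto M^{-1}$ acts freely on its spectrum. Put $\ell=\frac12\dim\mathcal B$.

**Lemma 4.2.** The representation scheme of $\pi_1N_{m,k}$ consists of $2m+1$ reduced abelian orbits and finitely many irreducible orbits. Along each irreducible orbit it is locally the product of the orbit with the spectrum of a local factor of $\mathcal B$. The lengths of these factors add up to $\ell$.

*Proof.* Since $H_1=\mathbb Z/4m$, there are $2m+1$ abelian characters. The Alexander polynomial of the knot, evaluated at $M^2$, is
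$$\varphi(M,2)=1+mk\,(2-M^2-M^{-2}),$$
which has no zeros with $|M|=1$. So there are no other reducible representations, and $H^1(N_{m,k};\operatorname{ad}\rho)=0$ for abelian $\rho$.

The irreducible locus is a principal $PGL_2$-bundle over its image in the character scheme. Where $M\neq\pm1$, the matrix $\rho(\gamma)$ is diagonalizable together with $\rho(\mu)$, so the equation $\rho(\gamma)=1$ is equivalent to $E=1$. Where $M=\pm1$ we have $E=-1$. Hence this image is the quotient of $\operatorname{Spec}\mathcal B$ by $M\mapsto M^{-1}$. ∎

**Proposition 4.3.** We have $\|\gamma\|\ge2\ell+4k$. Consequently,
$$\dim\mathrm{Sk}(N_{m,k})\ge2m+1+\ell+2k .$$

*Proof.* The number $\|\gamma\|$ is the degree of $E$ on the curve $\varphi=0$. So it is the number of zeros of $E-1$ on the smooth completion. The finite zeros contribute $2\ell$, and we shall find $4k$ more.

Put $\zeta=1/y$. Eliminating $\nu$ from (4.1) gives
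$$U_k(z)-U_{k-1}(z)+(z-2)\,U_{k-1}(z)\,\frac{\alpha}{(y-2)s}=0 ,$$
in which the fraction is $O(\zeta)$. The polynomial $U_k-U_{k-1}$ has $k$ simple roots. Near each of them the implicit function theorem gives a power series solution $z(\zeta)$.

Then $\nu=(z-2)/((y-2)s^2)=O(\zeta^{2m-1})$. The equation $M^2+M^{-2}=\zeta^{-1}-\nu$ can therefore be solved for $\zeta=M^{-2}+\cdots$ as a power series in $M^{-2}$. We obtain $k$ distinct places over $M=\infty$, at each of which
$$y\sim M^2,\qquad\nu=O(M^{2-4m}).$$

By (4.2), the numerator of $E-1$ is $\alpha(M^{4m+2}+1)-\beta(M^{4m}+M^2)$. It vanishes when $\nu=0$, because then
$$\alpha=\frac{M^{2m-1}+M^{1-2m}}{M+M^{-1}},\qquad\beta=\frac{M^{2m+1}+M^{-2m-1}}{M+M^{-1}} .$$
Give $M$ weight $1$ and $y$ weight $2$. The numerator has weight at most $6m$, so it is $\nu$ times a polynomial of weight at most $6m-2$. The denominator is asymptotic to $M^{2m+2}$. Hence $E-1=O(M^{-2})$ at each of our places.

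The symmetry $(M,E)\mapsto(M^{-1},E^{-1})$ gives $k$ further such places over $M=0$. The last assertion now follows from Theorem B. ∎

## 4.2. Floer Homology

Recall that $HP^*_\#(N)$ is the cohomology of a perverse sheaf $\mathcal P$ on the representation scheme. Locally, $\mathcal P$ is the sheaf of vanishing cycles of a function whose critical scheme is the representation scheme [AM].

**Lemma 4.4.** $\operatorname{rank}HP^0_\#(N_{m,k})\le2m+1+\ell$.

*Proof.* Let $O$ be an orbit, and let $e$ be the transversal length of the scheme along it. By Lemma 4.2 the transversal slice is a zero-dimensional complete intersection. So Behrend's function is constant along $O$, with value $(-1)^{\dim O}e$. By [Be] this function is the pointwise Euler characteristic of $\mathcal P$.

The characteristic cycle of $\mathcal P|_O$ is therefore a multiple of the zero section. Since $\mathcal P$ is perverse, it follows that rationally $\mathcal P|_O=\mathcal L[\dim O]$ for a local system $\mathcal L$ of rank $e$ [KS].

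The orbit is homotopy equivalent to a point, $S^2$ or $\mathbb{RP}^3$, in each case a closed manifold of real dimension $\dim_{\mathbb C}O$. Its contribution $H^{\dim O}(O;\mathcal L)$ to $HP^0_\#$ thus has rank at most $e$. ∎

*Proof of Theorem C.* The inequality follows from Proposition 4.3 and Lemma 4.4. By the classification of Brittenham and Wu [BW], the knots $K_{m,k}$ are hyperbolic and their exceptional slopes are integers of absolute value at most $4$. So $N_{m,k}$ is hyperbolic for $m\ge2$. ∎

## 4.3. Equivalent Phase Spaces

Now let $m=1$, so that $K_{1,k}$ is a twist knot, and write $N=N_{1,k}$.

**Lemma 4.5.** The group $\pi_1N$ has exactly $2k$ irreducible characters, all with binary dihedral image, and $\ell=2k$. For every representation $\rho$ we have $H^1(N;\operatorname{ad}\rho)=0$.

*Proof.* Here $s=\alpha=1$ and $\beta=y-1$, so
$$E-1=-\frac{\nu\,M^2(M^2+1)}{(y-1)M^2-1}.$$
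The denominator divides $W_{12}$ up to a power of $M$, so it is a unit on the curve $\varphi=0$. The function $\nu$ is also a unit, since $\nu=0$ forces $z=2$ and $\varphi=1$. Thus $\mathcal B$ is cut out by $M^2=-1$.

There $z=y^2-2$ and $\varphi=U_{2k}(y)+U_{2k-1}(y)$. This has $2k$ simple roots $\theta+\theta^{-1}$ with $\theta^{4k+1}=1$. So the character scheme is reduced, and $H^1$ vanishes at these characters. At the abelian ones it vanishes by the proof of Lemma 4.2.

Finally, $\rho(a)$ and $\rho(b)$ have trace zero and $\rho(ab^{-1})$ has finite order, so they generate a binary dihedral group. ∎

*Proof of Theorem D.* Proposition 4.3 gives $\dim\mathrm{Sk}(N)\ge4k+3$.

By Lemma 4.5 the manifold $N$ is not hyperbolic. Since $\gamma$ is a slope $\pm4$, the manifold $N$ is the toroidal filling of the twist knot at such a slope [BW]. It is the union of the twisted $I$-bundle over the Klein bottle and the exterior $E'$ of the $(2,2k+1)$ torus knot [Te].

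Pinch $E'$ to a solid torus. This gives a degree one map $f\colon N\to P_k$, which on fundamental groups abelianizes $\pi_1E'$. The manifold $P_k$ is a filling of the twisted $I$-bundle with $H_1=\mathbb Z/4$. All fillings of this bundle other than $S^1\times S^2$ and $\mathbb{RP}^3\#\mathbb{RP}^3$ are spherical, so $P_k$ is spherical.

Every representation of $\pi_1N$ is abelian on the unique subgroup of index two. This subgroup contains $\pi_1E'$, because $E'$ misses the Klein bottle. So every representation factors through the surjection $\pi_1N\to\pi_1P_k$. Hence $f^*\colon\mathrm{Loc}(P_k)\to\mathrm{Loc}(N)$ is an equivalence on groupoids of complex points.

On tangent complexes $f^*$ is the map $H^*(P_k;\operatorname{ad}\rho)\to H^*(N;\operatorname{ad}\rho)$. It is injective because $f$ has degree one. It is bijective in degree $0$, and hence in degree $3$ by duality. In degrees $1$ and $2$ the target vanishes, by Lemma 4.5 and duality. So $f^*$ is an equivalence of derived stacks. It preserves the AKSZ forms because $f$ preserves the fundamental class [CHS].

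It remains to bound $\mathrm{Sk}(P_k)$. The skein module of an irreducible non-Haken Seifert manifold is finitely generated over $\mathbb C[t^{\pm1}]$ [DKS2]. So $\dim\mathrm{Sk}(P_k)$ is at most the dimension of the specialization at $t=1$. This is the length of the character scheme, which is $2k+3$. ∎

# Appendix A. Background on Skein Modules and Two-Bridge Knots

In §A.1 we recall the basic facts about skein modules. In §A.2 we prove the gluing formula along a torus that was used in §3.1, and in §A.3 we describe the representations of two-bridge knot groups.

## A.1. Skein Modules

The Kauffman bracket skein module of an oriented 3-manifold is spanned by framed links, modulo the bracket relations with variable $A=-t$. We use three standard results.

- The skein algebra of the torus over $\mathbb C[t^{\pm1}]$ is $\mathcal A_0^\sigma$, and a simple closed curve $\gamma$ corresponds to $-(E_\gamma+E_{-\gamma})$. This is [FG], after multiplying the basis element of $i\mu+j\lambda$ by $(-1)^{i+j+ij}$.
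- At $t=1$ the skein module is the coordinate ring of the $SL_2$-character scheme [Bu, PS]. The element $E_\alpha+E_{-\alpha}$ then acts by $\operatorname{tr}\rho(\alpha)$.
- The skein module of the solid torus has a basis $e_1=\emptyset,e_2,\dots$ on which the meridian acts by $-(v^j+v^{-j})$.

## A.2. Gluing along a Torus

The following is a special case of the description of skein categories of tori in [GJV]. We include a direct proof.

**Lemma A.1.** Let $N=N_1\cup_TN_2$, where $T=\partial N_1=\partial N_2$ is a torus. Over $\Bbbk$ we have $\mathrm{Sk}(N)=\mathrm{Sk}(N_1)\otimes_{\mathrm{Sk}(T)}\mathrm{Sk}(N_2)$.

*Proof.* The module $\mathrm{Sk}(N)$ is the tensor product of the relative skein modules of $N_1$ and $N_2$ over the skein category of $T$ [GJS]. Only objects with an even number of points contribute.

So it suffices to show that, for $n\ge2$, the identity of $n$ points is a linear combination of tangles that factor through fewer points. Let $\mathcal Q$ be the endomorphism algebra of $n$ points modulo such tangles. We must show that $\mathcal Q=0$.

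Place the points close together on an essential circle $c\subset T$, and use the constant framing. In $\mathcal Q$ a crossing acts as the scalar $A^{\pm1}$. Let $x$ move the first point once around $T$ parallel to $c$. Let $y$ move the second point around a dual curve, along a path that crosses the first path once. The commutator of $x$ and $y$ is conjugate to a full twist of two strands, so $xy=A^{\pm2}yx$.

A closed curve parallel to $c$ can be moved from one side of the $n$ strands to the other by going around the torus. Resolving its crossings in both positions gives
$$A^nr+A^{-n}r^{-1}=A^{-n}r+A^nr^{-1},$$
where $r$ rotates the points cyclically along $c$. Hence $r^2=1$.

But $r$ is a scalar multiple of $x^{\pm1}$, so $x^2$ is a non-zero scalar. Now $x^2y=A^{\pm4}yx^2$ forces $\mathcal Q=0$. ∎

## A.3. Two-Bridge Knots

A two-bridge knot group has a presentation $\langle a,b\mid Wa=bW\rangle$, where $a$ and $b$ are meridians and $W$ is a word with exponent sum $e$. We recall the following from [Ri, HS].

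The non-abelian representations are conjugate to those of the form
$$a\mapsto\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad b\mapsto\begin{pmatrix}M&0\\2-y&M^{-1}\end{pmatrix},\qquad\varphi(M,y):=W_{11}+(M^{-1}-M)W_{12}=0 .$$
The polynomial $\varphi$ is invariant under $M\mapsto M^{-1}$ and has no repeated factors. Up to sign it is monic in $y$, of degree $d-1$, where $2d-1$ is the determinant of the knot.

On the curve $\varphi=0$ the entry $W_{12}$ is a unit. For a suitable orientation of the longitude, its eigenvalue is
$$L=-M^{-2e}\,\frac{W_{12}(M,y)}{W_{12}(M^{-1},y)} .\tag{A.1}$$
In particular, $L=-1$ whenever $M=\pm1$.

Finally, Lê [Lê] proved that the skein module of the exterior is free of rank $d$ over $\mathbb C[t^{\pm1}][M+M^{-1}]$. Its specialization at $t=1$ is $\mathbb C[M+M^{-1},y]/\big((y-2)\varphi\big)$, where $y=2$ is the line of abelian characters.
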